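\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\p}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Sym}{Sym}

\title[Gonality of modular curves in every characteristic]{A Yang-Li-Yau bound for the gonality of modular curves in every characteristic}
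\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a modular curve of index $m$ over an algebraically closed field of any characteristic has gonality
\[\gamma>\frac m{96}.\]
Igusa level structures are allowed. This proves the linear bound, uniform in the characteristic, conjectured by Poonen. The constant is the one which the Yang-Li-Yau inequality would give over $\CC$ under Selberg's eigenvalue conjecture, but our proof is algebraic and unconditional. We obtain similar bounds for Shimura curves over totally real fields and for linear series of higher dimension. As an application, the adelic monodromy group of a non-isotrivial elliptic curve over a curve $B$ has index less than $192\,\gamma(B)$.
\end{abstract}

\maketitle

\section{Introduction}

The gonality $\gamma(X)$ of a smooth projective curve $X$ over an algebraically closed field is the least degree of a non-constant rational function on $X$. Over $\CC$, give $X$ a conformal metric of area $\mu(X)$, and let $\lambda_1$ be the spectral gap of its Laplacian. The inequality of Yang-Yau~\cite{YY} and Li-Yau~\cite{LY} reads
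\[\lambda_1\,\mu(X)\leq 8\pi\,\gamma(X).\]
Abramovich~\cite{Abr} deduced that the modular curve of a congruence subgroup of index $m$ in $\mathrm{PSL}_2(\Z)$ has gonality at least $7m/800$. The estimate of Kim-Sarnak~\cite{KS} raises the constant to $325/2^{15}$, and Selberg's conjecture $\lambda_1\geq\frac14$ would give $1/96$.

\medskip

Such bounds control points of bounded degree and the size of Galois images, and they are wanted in positive characteristic as well. Cornelissen-Kato-Kool~\cite{CKK} and Amini-Kool~\cite{AK} found analogues of the inequality over non-Archimedean fields, using the Laplacian of a reduction graph. These give linear bounds for Drinfeld modular curves. They require the curve to degenerate, so they do not apply to a classical modular curve in characteristic $p$, which is defined over a finite field.

For these curves, Poonen~\cite{Poo} proved that the gonality tends to infinity with the index when $p$ is fixed. For level prime to $p$, his lower bound has order $\sqrt{m/p}$. He conjectured~\cite[\S1]{Poo} a bound $\gamma\geq cm$ with $c>0$ independent of both the curve and $p$. In this paper we prove that conjecture, with the constant predicted over $\CC$ by Selberg's conjecture.

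\medskip

To state the result, put $S=\Z_p^\times\times\prod_{\ell\neq p}\SL_2(\Z_\ell)$ in characteristic $p>0$, and $S=\SL_2(\widehat\Z)$ in characteristic zero. Each open subgroup $G\subseteq S$ containing $-1$ defines a modular curve $X_G$, see Section~\ref{sec:modular}.

\begin{thm}\label{thm:main}
Over any algebraically closed field, and for every open subgroup $G\subseteq S$ containing $-1$, we have
\[\gamma(X_G)>\frac{(S:G)}{96}.\]
\end{thm}

No constant larger than $1/60$ is possible, since $X(5)$ is rational. We get the following quantitative form of Poonen's uniform open image theorem.

\begin{cor}\label{cor:image}
Let $B$ be a curve over an algebraically closed field $k$, and let $E$ be an elliptic curve over $k(B)$ with $j(E)\notin k$. The image in $S$ of the Galois action on the torsion of $E$ has index less than $192\,\gamma(B)$. If $E(k(B))$ has a point of order $N$, with $N$ invertible in $k$, then $N<18\sqrt{\gamma(B)}$.
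\end{cor}

The method does not need cusps. For a Shimura curve $X$ over a totally real field $F$, let $\mu(X)$ be its hyperbolic area and $X_\p$ its geometric reduction at a good prime $\p$ of $F$, see Section~\ref{sec:shimura}.

\begin{thm}\label{thm:shimura}
Let $X$ be a Shimura curve, and $\p$ a good prime above $p$.
\begin{itemize}
\item[(1)] Over $\CC$ we have $\gamma(X)>\mu(X)/32\pi$. If $F_\p=\Q_p$, then also $\gamma(X_\p)>\mu(X)/32\pi$.
\item[(2)] If $p$ is odd and $F_\p/\Q_p$ is unramified, then $\gamma(X_\p)>\mu(X)/80\pi$.
\end{itemize}
\end{thm}

We do not treat ramified primes, or primes of residue degree greater than one above $2$.

For a linear series of dimension $r$ and degree $d$, Bourguignon-Li-Yau~\cite{BLY} proved $\lambda_1\mu(X)\leq4\pi\frac{r+1}rd$. Here too we obtain the conclusion corresponding to $\lambda_1=\frac14$. A linear series in characteristic $p$ is called $p$-independent if its usual Wronskian is non-zero.

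\begin{thm}\label{thm:series}
Let $X$ be a complex modular curve or a Shimura curve. Every linear series of dimension $r\geq1$ and degree $d$ on $X$ satisfies
\[d>\frac r{r+1}\cdot\frac{\mu(X)}{16\pi}.\]
The same holds for $p$-independent linear series on $X_\p$, if $\p$ is good, $F_\p=\Q_p$ and $p\geq(r+1)^2$.
\end{thm}

Here is an outline of the proof. In characteristic $p$, the de Rham bundle $H$ of the universal elliptic curve contains a Hodge line and a conjugate line, which coincide at the supersingular points. Given a linear series $V$, we define two linear forms on $V\otimes\Sym^{t-1}H$. The first evaluates $V$ at a point and kills the Hodge line. The second evaluates $V$ at the Frobenius image of the point and kills the conjugate line. The second form is horizontal, and agrees with the first at supersingular points. It follows that a Wronskian built from them vanishes there to high order. We use the $p$-curvature of $H$ to show that the Wronskian is non-zero, and then count its zeros. For a pencil, the best choice is $t\approx p/4$, and $\frac14$ appears as the maximum of $x(1-x)$. Primes of higher residue degree require a different non-vanishing argument. Igusa structures are handled by a ramification estimate.

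\medskip

The argument has several antecedents. For $t=1$ our determinant is that of St\"ohr-Voloch~\cite{SV}. The use of supersingular points to bound gonality over $\F_{p^2}$ is due to Ogg~\cite{Ogg}, and gives a constant of order $1/p$. The twist by a large symmetric power of $H$ is what removes this loss. The structure on $H$ which we use was studied by Ihara~\cite{Ih74}, and is essentially a nilpotent admissible indigenous bundle in the sense of Mochizuki~\cite{Moc}. Our non-vanishing arguments are in the spirit of Shidlovskii's lemma in transcendence theory. For Igusa curves with no other level structure, a linear bound follows from work of Schweizer, see~\cite{Poo}.

\medskip

The remainder of the introduction fixes notation and lists the known results that we use.

\subsection{Gonality and linear series}\label{sec:gon}
Curves are smooth, projective and connected over an algebraically closed field $k$. Gonality is unchanged by extension of algebraically closed fields. For a non-constant map $X'\to X$ of degree $n$, we have (see~\cite{Poo})
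\begin{equation}\label{eq:cover}
\gamma(X)\leq\gamma(X')\leq n\,\gamma(X).
\end{equation}
Suppose that the map is separable, and that $k(X')=k(X)(u)$ for a function $u$ of degree $d$ on $X'$. The Castelnuovo-Severi inequality gives $g(X')\leq ng(X)+(n-1)(d-1)$. Equivalently, the ramification divisor satisfies
\begin{equation}\label{eq:CS}
\deg\mathrm{Ram}(X'/X)\leq2(n-1)d.
\end{equation}

A linear series of dimension $r$ and degree $d$ is a subspace $V\subseteq H^0(X,L)$ with $\dim V=r+1$ and $\deg L=d$. Suppose $k$ has characteristic $p$, and put $K=k(X)$. Then $V$ is $p$-independent exactly when a basis of $V$ is linearly independent over $K^p$. This property survives removal of base points and separable pullback. A function $u$ of degree $\gamma(X)$ is not a $p$-th power, so the pencil $\langle1,u\rangle$ is $p$-independent.

\subsection{Modular curves}\label{sec:modular}
Let $k=\overline\F_p$ and let $N\geq3$ be prime to $p$. The curve $X(N)$ compactifies the moduli space of triples $(E,P,Q)$, where $(P,Q)$ is a basis of $E[N]$ with fixed Weil pairing. Its index is $m_N=\frac12|\SL_2(\Z/N)|$. Adding a generator of the kernel of the $e$-th iterated Verschiebung gives the Igusa cover $X(p^e;N)\to X(N)$. The group $S/\{\pm1\}$ acts on $X(p^e;N)$ through a quotient of order $\varphi(p^e)m_N$. The curve $X_G$ is the quotient $X(p^e;N)/G$, for $p^eN$ sufficiently divisible. In characteristic zero one omits the Igusa structure, and $\mu(X_G)=\frac\pi3(S:G)$. For modular curves, $F=\Q$ and a good prime is one not dividing the level.

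Let $C$ be the reduced divisor of cusps of $X(N)$, and $\Omega=\Omega^1_{X(N)}(C)$. We use the following facts, see \cite[Appendix~1]{Ka73}, \cite[Chapters 10 and 12]{KM} and~\cite{Igu}.

\begin{itemize}
\item[(M1)] We have $\deg\Omega=m_N/6$. The first de Rham cohomology of the universal curve extends to a bundle $H$ on $X(N)$, with Gauss-Manin connection $\nabla:H\to H\otimes\Omega$ and Hodge line subbundle $\omega$. The Kodaira-Spencer map $\omega\to(H/\omega)\otimes\Omega$ is an isomorphism. For the Tate curve with parameter $w$, there is a basis $e,e'$ of $H$ with $\nabla e=0$ and $\nabla e'=e\otimes dw/w$.
\item[(M2)] Away from $C$, the image of Frobenius is a $\nabla$-stable line subbundle of $H$. It meets $\omega$ exactly at the supersingular points, of which there are $(p-1)m_N/12$.
\item[(M3)] The cover $X(p^e;N)\to X(N)$ is Galois with group $(\Z/p^e)^\times$, and is totally ramified above each supersingular point. If $z$ is a uniformizer above such a point and $p^j$ exactly divides $a-1$, with $0\leq j<e$, then $a^*z-z$ has order $p^{2j}$.
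\end{itemize}

\subsection{Shimura curves}\label{sec:shimura}
Let $\mathsf B$ be a quaternion division algebra over $F$, split at exactly one real place. Let $U$ be a compact open subgroup of the finite adelic points of $\mathsf B^\times$. By a Shimura curve we mean a geometric component $X$ of the associated Shimura variety of level $U$. It is a quotient of the upper half plane, and $\mu(X)$ is its area for curvature $-1$. A prime $\p$ is good if $\mathsf B$ splits at $\p$ and $U=\mathrm{GL}_2(\cO_\p)\times U^\p$. Fix a place of $\overline\Q$ above $\p$, and let $q=p^f$ be the norm of $\p$.

For sufficiently small $U^\p$, the curve $X$ has smooth reduction $X_\p$ over $\overline\F_p$, and $\mu(X)=2\pi(2g(X)-2)$. Moreover the following hold, by work of Morita, Ihara and Carayol~\cite{Mor,Ih79,Ih81,Car}.

\begin{itemize}
\item[(S1)] There is a divisible $\cO_\p$-module $\cG$ on $X_\p$, of dimension one and $\cO_\p$-height two. On the completion of $X_\p$ at any closed point, it is the universal deformation in characteristic $p$ of its fiber.
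\item[(S2)] Call a point supersingular if the fiber of $\cG$ there is connected. Then $X_\p$ has a model over $\F_{q^2}$ on which all supersingular points are rational.
\end{itemize}

For $F\neq\Q$, the group $\cG$ is obtained by identifying $X$ with a component of a unitary Shimura curve, see \cite[\S\S4--6]{Car}. The action of Frobenius on supersingular points is described in \cite[\S11]{Car}.

For general $U^\p$, write $X=X'/\Lambda$, where $X'$ has small level and is good at $\p$, and $\Lambda$ is a finite group of automorphisms. Then $\mu(X')=|\Lambda|\mu(X)$, and we put $X_\p=X'_\p/\Lambda$.

\subsection{Connections and $p$-curvature}
Let $K$ be the function field of a curve in characteristic $p$, let $z$ be a separating variable, and put $\partial=d/dz$. Then $\partial^p=0$ and $\ker\partial=K^p$. The $p$-curvature of a $K$-vector space with connection is the $K$-linear operator $\psi=\nabla_\partial^p$. Up to a non-zero scalar it is independent of $z$. It commutes with $\nabla_\partial$, preserves every $\nabla$-stable subspace, and acts on tensor and symmetric products by the Leibniz rule. By Cartier's theorem, $\psi=0$ if and only if there is a horizontal basis. See \cite[\S5]{Ka70}. We write $\Fr$ for the absolute Frobenius.

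\section{Ihara structures and linear series}\label{sec:one}

In this section we isolate the properties of modular curves that we need, and prove the basic inequality. Let $X$ be a curve in characteristic $p$, with function field $K$. Let $C$ be a reduced effective divisor, put $\Omega=\Omega^1_X(C)$, and assume that $\chi:=\deg\Omega$ is positive.

\begin{defi}[Ihara structure]\label{def:ihara}
Let $q=p^f$, and assume $C=0$ if $f>1$. An Ihara structure of degree $f$ on $(X,C)$ consists of the following.
\begin{itemize}
\item[(a)] A rank two bundle $H_1$ with a connection $\nabla:H_1\to H_1\otimes\Omega$, whose $p$-curvature over $K$ is non-zero and nilpotent. Its kernel extends to a $\nabla$-stable line subbundle $\cN_1$. We denote by $H$ and $\cN$ the pullbacks of $H_1$ and $\cN_1$ by $\Fr^{f-1}$, with the pullback connection.
\item[(b)] A line subbundle $\omega\subset H$ such that $\nabla$ induces an isomorphism $\omega\to(H/\omega)\otimes\Omega$, and such that the zero divisor $\Sigma$ of $\cN\to H/\omega$ has degree
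\[\sigma=(q-1)\chi/2.\]
\item[(c)] A purely inseparable $k$-morphism $\Phi:X\to X$ of degree $q^2$ which fixes every point of $\Sigma$.
\end{itemize}
\end{defi}

The map $\cN\to H/\omega$ is non-zero because $\omega$ is not $\nabla$-stable. Write
\[\alpha:H\to\cA=H/\omega,\qquad\beta:H\to\cB=H/\cN\]
for the two quotients. If $a=\deg\cA$, then $\deg\omega=a+\chi$ and $\deg\cN=a-\sigma$. Thus
\begin{equation}\label{eq:degrees}
\deg H=2a+\chi,\qquad\deg\cB=a+\chi+\sigma.
\end{equation}
The next lemma does not use the assumption on the degree of $\Sigma$.

\begin{lemma}\label{lem:reduced}
The divisor $\Sigma$ is reduced and disjoint from $C$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$. Choose a local generator $\partial$ of $\Omega^\vee$, and a frame $w,w'$ of $H$ such that $w$ generates $\omega$. Then $\cN$ has a generator $w+bw'$ with $b(x)=0$. Its derivative lies in $\cN$, so is killed by $\alpha$ at $x$. This gives $\alpha(\nabla_\partial w)+(\partial b)\alpha(w')=0$ at $x$, and hence $(\partial b)(x)\neq0$. Therefore $b$ has a simple zero, and the vector field $\partial$ does not vanish at $x$.
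\end{proof}

Let $V\subseteq H^0(X,L)$ be a base point free linear series of dimension $r\geq1$ and degree $d$. Let $\ev:V\otimes\cO_X\to L$ be the evaluation map. For $t\geq1$, the bundle
\[\cE=V\otimes_k\Sym^{t-1}H\]
has rank $n=(r+1)t$. We give it the connection which is trivial on $V$. Since $\Phi$ is a $k$-morphism, $\Phi^*(V\otimes\cO_X)=V\otimes\cO_X$. We thus have two surjections
\begin{align*}
\eps&=\ev\otimes\alpha^{t-1}:\cE\longrightarrow M:=L\otimes\cA^{t-1},\\
\lambda&=\Phi^*\ev\otimes\beta^{t-1}:\cE\longrightarrow M':=\Phi^*L\otimes\cB^{t-1}.
\end{align*}
At $x\in\Sigma$ we have $\Phi(x)=x$ and $\omega(x)=\cN(x)$. Hence
\begin{equation}\label{eq:agree}
\ker\eps(x)=\ker\lambda(x)\qquad\text{for all }x\in\Sigma.
\end{equation}

Our determinants will be sections of the line bundle
\[\mathcal W=\det\cE^\vee\otimes M'\otimes M^{n-1}\otimes\Omega^{(n-1)(n-2)/2}.\]
By~\eqref{eq:degrees}, its degree is
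\begin{align*}
\deg\mathcal W={}&-\tfrac12n(t-1)(2a+\chi)+q^2d+(t-1)(a+\chi+\sigma)\\
&+(n-1)\bigl(d+(t-1)a\bigr)+\tfrac12(n-1)(n-2)\chi\\
={}&(q^2+n-1)d+(t-1)\sigma+\tfrac12(n-2)(n-t)\chi.
\end{align*}
Substituting $\sigma=(q-1)\chi/2$ in the inequality $(n-1)\sigma\leq\deg\mathcal W$, we obtain the following.

\begin{lemma}\label{lem:count}
If $\mathcal W$ has a non-zero section vanishing on $(n-1)\Sigma$, then
\begin{equation}\label{eq:basic}
d\geq\frac r{r+1}\cdot\frac{n(q+1-n)}{q^2+n-1}\cdot\frac\chi2.
\end{equation}
\end{lemma}

\begin{thm}\label{thm:one}
Suppose that $(X,C)$ has an Ihara structure of degree one, that $V$ is $p$-independent, and that $1\leq t\leq p$. Then~\eqref{eq:basic} holds, with $q=p$ and $n=(r+1)t$.
\end{thm}

\begin{proof}
Locally, choose generators of $M$ and $M'$, and a generator $\partial$ of $\Omega^\vee$. Then $\eps$ and $\lambda$ become sections of $\cE^\vee$. Put
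\[W=\lambda\wedge\eps\wedge\nabla_\partial\eps\wedge\dots\wedge\nabla_\partial^{n-2}\eps.\]
A change of generators acts on the list $\eps,\dots,\nabla_\partial^{n-2}\eps$ by a triangular matrix. Its diagonal entries are the transition functions of $M\otimes\Omega^j$, for $0\leq j\leq n-2$. So $W$ is a global section of $\mathcal W$. By Lemma~\ref{lem:count}, it suffices to prove the next two claims.

\begin{claim*}[1]
The section $W$ vanishes to order at least $n-1$ at each $x\in\Sigma$.
\end{claim*}

\noindent\emph{Proof of Claim (1).} The coordinates of $\Phi^*\ev$ are pullbacks of functions by $\Phi$, so they have derivative zero. Also $\ker\beta=\cN$ is $\nabla$-stable. Hence $\lambda$ generates a $\nabla$-stable line subbundle of $\cE^\vee$. The quotient is a bundle of rank $n-1$ with a connection. If $\bar\eps$ is the image of $\eps$ in it, then $W$ is identified with
\[\bar\eps\wedge\nabla_\partial\bar\eps\wedge\dots\wedge\nabla_\partial^{n-2}\bar\eps.\]
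By~\eqref{eq:agree}, we can write $\bar\eps=zv$, where $z$ is a uniformizer at $x$ and $v$ is regular. The Leibniz rule gives $W=z^{n-1}\,v\wedge\nabla_\partial v\wedge\dots\wedge\nabla_\partial^{n-2}v$.

\begin{claim*}[2]
The section $W$ is non-zero.
\end{claim*}

\noindent\emph{Proof of Claim (2).} We work over $K$, with $\partial=d/dz$. Let $U\subseteq\cE_K$ be the common kernel of all the forms $\nabla_\partial^j\eps$, $j\geq0$. It is $\nabla$-stable. We show that $U=0$.

Suppose not. The $p$-curvature $\psi$ of $\cE$ is nilpotent and preserves $U$. So $U_0=U\cap\ker\psi$ is non-zero, and it is again $\nabla$-stable. Choose a horizontal generator $e$ of $\cN_K$, and $e'\in H_K$ with $\psi(e')=e$. Then
\[\psi(e^{t-1-j}e'^{\,j})=j\,e^{t-j}e'^{\,j-1}.\]
Since $t\leq p$, it follows that $\ker\psi=V\otimes Ke^{t-1}$. On this space, $\nabla_\partial$ differentiates the coordinates with respect to a basis $v_0,\dots,v_r$ of $V$.

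Take a non-zero vector $\sum b_iv_i\otimes e^{t-1}\in U_0$ with as few non-zero coordinates as possible, one of them equal to $1$. Its derivative has fewer non-zero coordinates, and so vanishes. Thus all $b_i$ lie in $K^p$. Since $\eps$ kills this vector and $\alpha(e)\neq0$, we get $\sum b_iv_i=0$ in $L_K$. This contradicts $p$-independence.

Hence the forms $\nabla_\partial^j\eps$ span $\cE_K^\vee$. Once one of them lies in the span of its predecessors, so do all later ones. It follows that the first $n$ form a basis. In the same way, the first $n-1$ of the $\nabla_\partial^j\bar\eps$ form a basis of $\cE^\vee_K/K\lambda$. This proves the claim and the theorem.
\end{proof}

\begin{cor}\label{cor:one}
If $(X,C)$ has an Ihara structure of degree one, then $\gamma(X)>\chi/16$. If in addition $p\geq(r+1)^2$, every $p$-independent linear series of dimension $r\geq1$ on $X$ has degree greater than $\frac r{r+1}\cdot\frac\chi8$.
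\end{cor}

\begin{proof}
We may remove base points. Put $s=r+1$. By Theorem~\ref{thm:one}, it is enough to find $n=st$, with $1\leq t\leq p$, such that $4n(p+1-n)>p^2+n-1$. This inequality is equivalent to
\begin{equation}\label{eq:choice}
(2n-p-1)^2<2p+2-n.
\end{equation}
If $p\geq s^2$, take for $n$ a multiple of $s$ closest to $(p+1)/2$. Then $0<n\leq p$ and $|2n-p-1|\leq s$, while
\[2p+2-n\geq\tfrac12(3p+3-s)>s^2.\]
This proves the second assertion, and also the first for $p\geq5$. For $r=1$ and $p\in\{2,3\}$, the choice $n=2$ satisfies~\eqref{eq:choice}.
\end{proof}

\begin{remark}
The number of rational points alone cannot give such a bound. The tower of Garcia-Stichtenoth~\cite{GS} consists of curves over $\F_{p^2}$ of genus $g\to\infty$ with $(p-1+o(1))g$ rational points, whose gonality is at most $(1+o(1))g/p$.
\end{remark}

\section{Ihara structures of higher degree and Pad\'e approximation}\label{sec:higher}

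This section is needed only for Theorem~\ref{thm:shimura}(2). Its aim is the following result.

\begin{thm}\label{thm:higher}
If $p$ is odd and $X$ has an Ihara structure of degree $f\geq2$, then $\gamma(X)>\chi/40$.
\end{thm}

We need jets of order larger than $p$, and we will only prove non-vanishing for enough values of $t$. Keep the notation of Section~\ref{sec:one}, and put $q'=q/p$. Let $V=\langle1,u\rangle$ be a pencil of degree $\gamma(X)$, so that $du\neq0$ and $n=2t$.

\subsection{The determinant}
Let $I$ be the ideal of the diagonal in $X\times X$, and let $\Delta_\nu$ be the subscheme defined by $I^\nu$. For a function $b$, write $b_1,b_2$ for its pullbacks by the projections $\pi_1,\pi_2$. For a local coordinate $z$, put $\delta=z_1-z_2$ and $\partial=d/dz$. The truncated Taylor formula
\[\pi_1^*v\longmapsto\sum_{j=0}^{p-1}\frac{\delta^j}{j!}\,\pi_2^*(\nabla_\partial^jv)\]
defines an isomorphism $\pi_1^*H_1\simeq\pi_2^*H_1$ on $\Delta_p$, independent of $z$. Pulling back by $\Fr^{f-1}$, we get an isomorphism $\iota:\pi_1^*H\simeq\pi_2^*H$ on $\Delta_q$. It is the identity on the diagonal and preserves $\cN$. We extend it to $\cE$ by the identity on $V$.

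Let $1\leq t\leq(q+1)/2$ and $\nu=2t-1$. The bundle $J=\pi_{1*}(\pi_2^*M|_{\Delta_\nu})$ has a filtration with quotients $M\otimes\Omega^j$, $0\leq j<\nu$. The composite $\pi_2^*\eps\circ\iota$ gives an $\cO_X$-linear map $\eps_\nu:\cE\to J$. Therefore
\[W_t=\det\bigl((\eps_\nu,\lambda):\cE\to J\oplus M'\bigr)\]
is a section of $\mathcal W$.

\begin{lemma}\label{lem:vanish}
The section $W_t$ vanishes on $(2t-1)\Sigma$.
\end{lemma}

\begin{proof}
Let $x\in\Sigma$, and let $Z\subset X$ be the subscheme $\nu x$. Restricting $\iota$ to $Z\times\{x\}\subset\Delta_\nu$ identifies $\cE|_Z$ with $\cE(x)\otimes\cO_Z$. The morphism $\Phi|_Z$ is constant with value $x$, and $\iota$ preserves $\cN$. So $\lambda|_Z$ has the same kernel as $\lambda(x)\otimes1$, and by~\eqref{eq:agree} as $\eps(x)\otimes1$.

On the other hand, $\eps(x)\otimes1$ is the composite of $\eps_\nu|_Z$ with the restriction map $J|_Z\to M(x)\otimes\cO_Z$. Thus $\lambda|_Z$ factors through $\eps_\nu|_Z$, and the determinant vanishes on $Z$.
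\end{proof}

\subsection{Non-vanishing}
The local ring of $\Delta_q$ at its generic point is
\[R=K\otimes_{K^q}K=K[\delta]/(\delta^q),\]
and we still write $I$ for its maximal ideal. By Cartier's theorem, $H_1$ has a basis $e,e'$ over $K$, with $e$ generating $\cN_1$, such that
\[\nabla_\partial e=0,\qquad\nabla_\partial e'=he\]
for some $h\in K$. The $p$-curvature is non-zero, so $\partial^{p-1}h\neq0$. Let $\mathsf e,\mathsf e'$ be the pulled back basis of $H_K$. It is horizontal, because $f\geq2$. Put $c=\alpha(\mathsf e')/\alpha(\mathsf e)$. Then $\omega$ is spanned by $\mathsf e'-c\,\mathsf e$, and Definition~\ref{def:ihara}(b) gives $dc\neq0$.

Trivialize $\cA$ by $\alpha(\mathsf e)$ and $\cB$ by $\beta(\mathsf e')$. The map $\pi_2^*\alpha\circ\iota$ sends $\mathsf e$ to $1$, and $\mathsf e'$ to
\begin{equation}\label{eq:tau}
\tau=c_2+\Bigl(\sum_{j=1}^{p-1}\frac{\delta^j}{j!}(\partial^{j-1}h)_2\Bigr)^{q'}\in R.
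\end{equation}
The element $\xi=\tau-c_1$ is congruent to $c_2-c_1$ modulo $I^2$, so it generates $I$. For $P\in K[Y]$, we form $P(\tau)$ by letting the coefficients act through the first factor of $R$. As $\tau=c_1+\xi$, we have
\begin{equation}\label{eq:order}
P(\tau)\in I^j\ \text{ and }\ \deg P<j\leq q\quad\Longrightarrow\quad P=0.
\end{equation}

The next lemma says that $u$ cannot be too well approximated by a rational function of $\tau$.

\begin{lemma}\label{lem:pade}
Let $P,Q\in K[Y]$ have degree at most $\rho$, with $Q(\tau)$ a unit. If $2\rho+q'<\nu\leq q$, then $P(\tau)+Q(\tau)u_2\notin I^\nu$.
\end{lemma}

\begin{proof}
Suppose the contrary. A common factor of $P$ and $Q$ takes a unit value at $\tau$, so we may assume that $P,Q$ are coprime and that $Q$ is monic.

For $0\leq i<f$, define a derivation $\partial_i$ of $K^{p^i}$ by $\partial_i(b^{p^i})=(\partial b)^{p^i}$. It acts through the first factor on the subring $R_i=K^{p^i}\otimes_{K^q}K$ of $R$. This subring consists of the polynomials in $\delta^{p^i}$ with coefficients in the second factor, and $\partial_i$ is differentiation with respect to $\delta^{p^i}$. In particular, $\partial_i$ lowers the $I$-adic order by at most $q'$. By~\eqref{eq:tau} and Taylor's formula, $\tau$ belongs to every $R_i$, and
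\[\partial_i\tau=0\quad(i<f-1),\qquad\partial_{f-1}\tau\equiv h_1^{q'}\pmod{I^{q-q'}}.\]
Extend $\partial_i$ to a derivation $\Theta_i$ of $K^{p^i}[Y]$, by $\Theta_iY=0$ for $i<f-1$ and $\Theta_{f-1}Y=h^{q'}$.

Suppose that $P,Q\in K^{p^i}[Y]$. Applying $\partial_i$ to the assumed relation, we get
\[(\Theta_iP)(\tau)+(\Theta_iQ)(\tau)\,u_2\in I^{\nu-q'}.\]
Eliminating $u_2$ gives $(Q\,\Theta_iP-P\,\Theta_iQ)(\tau)\in I^{\nu-q'}$. This polynomial has degree at most $2\rho<\nu-q'$, so it is zero by~\eqref{eq:order}. Hence $Q$ divides $\Theta_iQ$. Since $Q$ is monic, $\Theta_iQ$ has smaller degree than $Q$. We conclude that $\Theta_iQ=\Theta_iP=0$.

For $i<f-1$, this means that $P,Q\in K^{p^{i+1}}[Y]$. By induction from $i=0$, both polynomials lie in $K^{q'}[Y]$ and are killed by $\Theta_{f-1}$. Now
\[\Theta_{f-1}^p=(\partial^{p-1}h)^{q'}\frac d{dY},\]
because both sides are derivations which agree on $K^{q'}$ and on $Y$. So $dP/dY=dQ/dY=0$. It follows that $u_2\equiv b_1\pmod{I^2}$, where $b=-P(c)/Q(c)$. Reducing modulo $I$ gives $b=u$. Hence $du=0$, a contradiction.
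\end{proof}

\begin{prop}\label{prop:gaps}
Among any $q'+1$ consecutive integers in $[1,(q+1)/2]$, there is a $t$ with $W_t\neq0$.
\end{prop}

\begin{proof}
Identify $\mathsf e^{t-1-j}\mathsf e'^{\,j}$ with $Y^j$. An element of $\cE_K$ is then a pair $(P,Q)$ of polynomials of degree less than $t$. Its image under $\eps_{2t-1}$ is $P(\tau)+Q(\tau)u_2$ modulo $I^{2t-1}$. Its image under $\lambda$ is the coefficient of $Y^{t-1}$ in $P+u^*Q$, where $u^*=u\circ\Phi$. Write
\[g=u_2-u^*_1=\sum_{i<q}g_i\xi^i,\]
with coefficients $g_i$ in the first factor. Thus $W_t=0$ if and only if there is $Q\neq0$ of degree less than $t$ such that the coefficients of $\xi^{t-1},\dots,\xi^{2t-2}$ in $Q(\tau)g$ vanish. In other words, $W_t=0$ if and only if the Hankel determinant $D_t=\det(g_{i+j})_{0\leq i,j<t}$ is zero. Put $D_0=1$.

Suppose that the proposition fails. Then there is $\rho\geq0$ with $\rho+q'+1\leq(q+1)/2$, such that
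\[D_\rho\neq0,\qquad D_{\rho+1}=\dots=D_{\rho+q'+1}=0.\]
We use a classical computation with Hankel determinants. As $D_\rho\neq0$, there is a polynomial $Q$ with $Q(\tau)=\sum_{j\leq\rho}Q_j\xi^j$ and $Q_0=1$, such that the coefficients $y_i$ of $Q(\tau)g=\sum y_i\xi^i$ vanish for $\rho\leq i<2\rho$.

Assume that $y_i=0$ for $\rho\leq i<2\rho+l$, where $0\leq l\leq q'$. In the matrix of $D_{\rho+l+1}$, replace row $i$ by $\sum_jQ_j\cdot(\text{row }i-j)$ for each $i\geq\rho$. This is a unipotent operation, and the new row $i$ is $(y_{i+j})_j$. The matrix becomes block triangular, with an anti-triangular second block. So
\[0=D_{\rho+l+1}=\pm D_\rho\,y_{2\rho+l}^{\,l+1}.\]
By induction, $y_i=0$ for $\rho\leq i<\nu:=2\rho+q'+1$, and $\nu\leq q$. Hence $Q(\tau)u_2$ is congruent modulo $I^\nu$ to a polynomial in $\tau$ of degree at most $\rho$. This contradicts Lemma~\ref{lem:pade}.
\end{proof}

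\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Since $p\geq3$ and $f\geq2$, we have $q\geq9$ and $q'\leq q/3$. The interval
\[\Bigl|t-\frac{q+1}4\Bigr|\leq\frac{q'+1}2\]
lies strictly between $0$ and $(q+1)/2$, and contains at least $q'+1$ integers. By Proposition~\ref{prop:gaps}, it contains a $t$ with $W_t\neq0$. For this $t$,
\[t(q+1-2t)\geq\frac{(q+1)^2}8-\frac{(q/3+1)^2}2=\frac{5q^2-6q-27}{72}.\]
Lemmas~\ref{lem:count} and~\ref{lem:vanish} now give
\[\gamma(X)\geq\frac{t(q+1-2t)}{q^2+2t-1}\cdot\frac\chi2>\frac{5q^2-6q-27}{144(q^2+q)}\,\chi\geq\frac\chi{40}.\]
The last inequality is equivalent to $(q-9)(7q+15)\geq0$.
\end{proof}

\section{Ihara structures on modular and Shimura curves}

We now check that Definition~\ref{def:ihara} applies to our curves. The two $p$-curvature computations below are instances of Katz's relation between $p$-curvature and the Kodaira-Spencer map~\cite{Ka72}.

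\begin{prop}\label{prop:modular}
For $N\geq3$ prime to $p$, the curve $X(N)$ over $\overline\F_p$, with its divisor of cusps, has an Ihara structure of degree one with $\chi=m_N/6$.
\end{prop}

\begin{proof}
Take $H_1=H$ and $\omega$ from (M1). On the Tate curve, with $\partial=d/dw$, we have $\psi(e)=0$ and
\[\psi(e')=\partial^{p-1}(w^{-1})\,e=-w^{-p}e.\]
So $\psi$ is non-zero and nilpotent. Any $\nabla$-stable line is $\psi$-stable, and therefore equals $\cN$. By (M2) and Lemma~\ref{lem:reduced}, $\Sigma$ is the reduced supersingular divisor. Its degree is $(p-1)m_N/12=(p-1)\chi/2$.

Consider the moduli scheme of all triples $(E,P,Q)$, with arbitrary Weil pairing. It is defined over $\F_p$. Compose its $p^2$-Frobenius endomorphism with the automorphism which multiplies the level structure by $p^{-1}$. We get a purely inseparable $k$-morphism of degree $p^2$,
\[\Phi(E,P,Q)=\bigl(E^{(p^2)},\,p^{-1}\pi P,\,p^{-1}\pi Q\bigr),\]
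where $\pi:E\to E^{(p^2)}$ is the relative Frobenius. It preserves the Weil pairing, so it defines an endomorphism of $X(N)$. If $E$ is supersingular, then $\ker\pi=E[p]$. There is then an isomorphism $E^{(p^2)}\simeq E$ which carries $\pi$ to multiplication by $p$. Hence $\Phi$ fixes $(E,P,Q)$.
\end{proof}

\begin{prop}\label{prop:shimura}
Let $X$ be a Shimura curve, and let $\p$ be a good prime with $F_\p/\Q_p$ unramified of degree $f$. If $U^\p$ is sufficiently small, then $X_\p$ has an Ihara structure of degree $f$, with $C=0$ and $\chi=\mu(X)/2\pi$.
\end{prop}

\begin{proof}
We use contravariant Dieudonn\'e theory~\cite{BBM}. The crystal of $\cG$ gives a bundle with connection $\DD$ on $X_\p$, with Hodge line subbundle $\omega$. The action of $\cO_\p/p=\F_q$ splits it as a horizontal sum $\bigoplus_{i\in\Z/f}\DD_i$ of bundles of rank two. We number them so that $\omega\subset\DD_0$, and so that Frobenius gives horizontal maps $\Fr^*\DD_i\to\DD_{i+1}$. These maps are isomorphisms for $i\neq0$. For $i=0$ the kernel is $\Fr^*\omega$, and Verschiebung identifies the cokernel with $\Fr^*\omega$.

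Put $H_1=\DD_1$, so that $H\simeq\DD_0$ as bundles with connection. By Grothendieck-Messing theory, the universality in (S1) says that $\omega\to(H/\omega)\otimes\Omega$ is an isomorphism.

To compute the $p$-curvature, lift a completed local ring $k[[z]]$ to $W(k)[[z]]$, with Frobenius lift $z\mapsto z^p$. The crystal gives a free module with a connection and a semilinear Frobenius $\phi$, satisfying
\[\nabla_\partial\phi=pz^{p-1}\phi\nabla_\partial.\]
Choose a basis $w,w'$ of its component of index $0$, with $w$ lifting a generator of $\omega$. Then $\nabla_\partial w\equiv bw'$ modulo $p$ and $w$, for a unit $b$. Also $\phi(w)$ is divisible by $p$. Put $e=\phi(w')$ and $e'=\phi(w)/p$. Modulo $p$, we find
\[e\neq0,\qquad\nabla_\partial e=0,\qquad\nabla_\partial e'=z^{p-1}b^pe.\]
Thus $\psi(e)=0$ and $\psi(e')=-b^pe$. So $\psi$ is non-zero and nilpotent on $H_1$, and $\cN_1$ is the image of $\Fr^*\DD_0$.

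It follows that $\cN_1\simeq\cA^p$ and $\cN\simeq\cA^q$. Moreover $\deg\DD_1=p\deg\DD_0$ and $\deg\DD_0=p^{f-1}\deg\DD_1$, so $\deg H=0$. Hence $\deg\cA=-\chi/2$, and
\[\deg\Sigma=(1-q)\deg\cA=(q-1)\chi/2.\]
At a point of $\Sigma$ we have $\cN=\omega$, so Frobenius is nilpotent on the fiber of $\DD$ and the point is supersingular. We can therefore take for $\Phi$ the Frobenius endomorphism of the model in (S2).
\end{proof}

\section{Proof of the lower bounds on gonality}

\subsection{Proof of Theorems~\ref{thm:shimura} and~\ref{thm:series}}
Under passage to a smaller level, the area is multiplied by the degree of the covering. The degree of a linear series is multiplied by at most the same factor, and $p$-independence is preserved. We may therefore assume that $X=X(N)$ with $N\geq3$, or that $X$ is a Shimura curve of small level. In both cases $\chi=\mu(X)/2\pi$. The assertions in characteristic $p$ follow from Propositions~\ref{prop:modular} and~\ref{prop:shimura}, Corollary~\ref{cor:one} and Theorem~\ref{thm:higher}.

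Suppose now that $X$ has a linear series of dimension $r$ and degree $d$ over $\CC$. Such series are parametrized by a scheme of finite type over $\overline\Q$, so there is one over a number field. Its Wronskian is non-zero. Hence it reduces to a $p$-independent series of the same dimension and degree at all but finitely many places. Take a place above a sufficiently large prime $p$ which splits completely in $F$. The bound in characteristic $p$ gives Theorem~\ref{thm:series} over $\CC$. The case $r=1$ is the remaining assertion of Theorem~\ref{thm:shimura}.\qed

\subsection{Proof of Theorem~\ref{thm:main}}
In characteristic zero, this is Theorem~\ref{thm:series} with $r=1$. So let $k=\overline\F_p$. By~\eqref{eq:cover}, it suffices to show that for $N\geq3$, every non-constant function $u$ on $X(p^e;N)$ has degree greater than $\varphi(p^e)m_N/96$.

Let $X'$ be the intermediate curve with function field $k(X(N))(u)$. Let $n$ be its degree over $X(N)$, and $d$ the degree of $u$ on $X'$. The degree of $u$ on $X(p^e;N)$ is $\varphi(p^e)d/n$, so we must show that
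\[d>n\,m_N/96.\]
For $n=1$, this follows from Proposition~\ref{prop:modular} and Corollary~\ref{cor:one}. For $n>1$, inequality~\eqref{eq:CS} and the following claim give the stronger bound $d\geq n\,m_N/48$.

\begin{claim*}
We have $\deg\mathrm{Ram}(X'/X(N))\geq n(n-1)\,m_N/24$.
\end{claim*}

\begin{proof}
Let $\eta$ be a primitive character of $(\Z/p^j)^\times$, with $j\geq1$. Let $G_i$ be the lower ramification groups of $X(p^j;N)\to X(N)$ at a supersingular point. The conductor exponent of $\eta$ there is the sum of $|G_i|/|G_0|$ over the $i\geq0$ such that $\eta$ is non-trivial on $G_i$, see \cite[Chapter~VI]{Ser}.

This exponent is at least $p^{j-1}$. For $j=1$ this is clear. For $j\geq2$, the character is non-trivial on the subgroup $\{a\equiv1\bmod p^{j-1}\}$, which has order $p$. By (M3), this subgroup lies in $G_i$ for $0\leq i<p^{2j-2}$. So the exponent is at least $p^{2j-1}/\varphi(p^j)\geq p^{j-1}$. Summing over the supersingular points, we see that the conductor of $\eta$ has degree at least $\varphi(p^j)m_N/12$.

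List the characters $\eta_1=1,\eta_2,\dots,\eta_n$ of the abelian cover $X'\to X(N)$ in order of increasing primitive modulus. If $\eta_i$ is primitive modulo $p^j$, then $\eta_1,\dots,\eta_i$ all factor through $(\Z/p^j)^\times$, so $i\leq\varphi(p^j)$. The conductor-discriminant formula gives
\[\deg\mathrm{Ram}(X'/X(N))\geq\frac{m_N}{12}\sum_{i=2}^ni\geq\frac{n(n-1)}{24}\,m_N.\]
This proves the claim and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:image}}
We argue as in~\cite{Poo}. Let $G$ be an open subgroup of $S$ containing $-1$ and the Galois image. Then $E$ defines a non-constant map $B\to X_G$. By Theorem~\ref{thm:main} and~\eqref{eq:cover},
\[(S:G)<96\,\gamma(B).\]
The closed subgroup generated by $-1$ and the Galois image is the intersection of these groups $G$. They are stable under finite intersections, so it satisfies the same bound. Omitting $-1$ at most doubles the index.

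A rational point of order $N\geq3$, with $N$ invertible in $k$, gives a non-constant map $B\to X_1(N)$. The index of $X_1(N)$ is $\frac12N^2\prod_{\ell\mid N}(1-\ell^{-2})>3N^2/\pi^2$. Hence $N^2<32\pi^2\gamma(B)<18^2\,\gamma(B)$. For $N\leq2$ the bound is trivial.\qed

\end{document}
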